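# Berger's antipodal inequality on the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Riemannian two-sphere admitting a continuous self-map that moves every point by at least $\delta$ has area at least $4\delta^2/\pi$. Equality holds only for the antipodal map of a round sphere. This determines the optimal constant in an inequality of Berger from 1977. The same proof shows that every Riemannian two-sphere of area $A$ carries a closed geodesic of length at most $2\sqrt{\pi A}$, improving Rotman's bound $4\sqrt{2A}$.

## 1. Introduction

Throughout, $M$ is the two-sphere and $g$ is a smooth Riemannian metric on it, with distance $d$, area $A$ and Gauss curvature $K$.

Berger [Be1] proved that if an involution $F$ of $M$ satisfies $d(x,F(x))\ge\delta$ for all $x$, then $A\ge \delta^2/2$. Croke's proof [Cr3, Theorem 1.4] applies to every continuous $F$. The optimal constant is conjectured to be $4/\pi$, the value for the round sphere. Dibble and Hoisington [DH] record the problem as open in 2026.

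When $F$ is an *isometric* involution, the sharp bound is Pu's systolic inequality for $\mathbb{RP}^2$ [Pu]. Montezuma and Ribeiro [MR] recently obtained area bounds for a related min-max width of the distance function, on spheres without stable closed geodesics.

We prove the conjecture with no further assumption on $g$ or $F$.

**Theorem 1.** *Let $F:M\to M$ be continuous, with $d(x,F(x))\ge\delta>0$ for all $x$. Then*
$$A\ \ge\ \frac4\pi\,\delta^2 .$$
*Equality holds if and only if $K\equiv\pi^2/\delta^2$ and $F$ is the antipodal map.*

There is also a Borsuk–Ulam form for complexes.

**Theorem 2.** *Let $X$ be a finite simplicial $2$-complex, and let $\alpha\in H^1(X;\mathbb Z_2)$ satisfy $\alpha\cup\alpha\ne0$. Let $\hat X$ be the associated double cover, with deck involution $\tau$. For every continuous $f:\hat X\to M$ there is a point $z$ with*
$$d\big(f(z),f(\tau z)\big)\le\tfrac12\sqrt{\pi A}.$$

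Let $\ell$ be the length of a shortest nonconstant closed geodesic of $M$. Croke [Cr2] proved $\ell\le31\sqrt A$. After improvements in [NR, Sa], the best bound I know is Rotman's, $\ell\le4\sqrt2\,\sqrt A\approx5.66\sqrt A$ [Ro].

**Theorem 3.** *Every Riemannian two-sphere satisfies $\ell\le2\sqrt{\pi}\,\sqrt A\approx3.55\sqrt A$.*

Theorem 1 also gives two sharp local forms of Berger's isoembolic inequality [Be2].

**Corollary 4.** *Let $N$ be a complete Riemannian manifold and $p\in N$.*

*(a) If $\dim N=2$ and $0<r\le\operatorname{inj}N$, then $\operatorname{Area}B(p,r)\ge 4r^2/\pi$.*

*(b) If $\dim N=3$ and $0<r\le\frac12\operatorname{inj}N$, then $\operatorname{Area}\partial B(p,r)\ge16r^2/\pi$.*

*Both constants are attained on round spheres.*

For comparison, Croke's isoperimetric inequality [Cr1] gives the constant $64/(9\pi)$ in (b). We do not obtain the conjectured optimal constant $12^{1/4}$ in Theorem 3. Nor do we prove the separate conjecture that $\operatorname{Area}B(p,r)\ge8r^2/\pi$ on surfaces when $r\le\frac12\operatorname{inj}N$; see [CS].

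### Method

The proof of Theorem 2 shares a step with work of Borghini [Bo], which builds on Guth [Gu]. One realizes a mod 2 class detected by a cup product by a closed surface, and uses only the cohomological information on that surface. Its genus and its own systole play no role.

Here the surface (for Theorem 1, simply $M$) parametrizes pairs of distant points of $M$. It selects an "inside" for every short loop in $M$, continuously and additively. We call this structure a *filling rule*. It is a continuous analogue of the tangles of Robertson and Seymour [RS].

We then carry a filling rule along the Ricci flow. The only obstructions are certain closed geodesics and geodesic theta-graphs, and these satisfy a sharp integral curvature bound. Comparing the decay of a geometric quantity with the extinction time follows Perelman [Pe], Colding–Minicozzi [CoM] and Bray–Brendle–Eichmair–Neves [BBEN].

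Besides textbook facts, we use the following three results.

* **Realization** (Thom; see [Bo, Lemma 2.1]). Every class in $H_2(X;\mathbb Z_2)$ is the image of the fundamental class of a closed surface, possibly nonorientable or disconnected.
* **Ricci flow** (Hamilton [Ha], Chow [Ch]). The solution of $\partial_tg_t=-2K_{g_t}g_t$ with $g_0=g$ exists on $[0,T)$, where $T=A/8\pi$. As $t\to T$, the metric $g_t/(2(T-t))$ converges smoothly to a metric of curvature $1$.
* **Min-max** (Calabi–Cao [CC]; in this form [ChM, Theorem 1.2]). The first width of $(M,g)$ is a sum of lengths of closed geodesics. Hence every sweepout of $M$ by mod 2 one-cycles, without concentration of mass, has supremal mass at least $\ell$. This is used only for Theorem 3.

## 2. Filling rules

Paths and loops are absolutely continuous. We give them the $W^{1,1}$ topology, using an embedding $M\subset\mathbb R^3$. The loop space is locally path-connected. The length $L(p)$ and the arclength integral $\int_pV$ of a continuous function $V$ depend continuously on $p$.

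We use three standard continuous deformations:

* sliding an endpoint along a path;
* moving the vertices of a broken geodesic whose edges are shorter than the injectivity radius;
* *straightening* a path shorter than the injectivity radius, by replacing longer and longer initial arcs with minimizing geodesics.

Straightening fixes the endpoints and does not increase length.

A *filling* of a loop $\gamma$ is a function $u:M\setminus\gamma\to\mathbb Z_2$ such that, for $a\neq b$, the sum $u(a)+u(b)$ is the class of $\gamma$ in $H_1(M\setminus\{a,b\};\mathbb Z_2)=\mathbb Z_2$. Thus $u$ is a mod 2 winding number, and it is locally constant. The image of $\gamma$ has measure zero, and $\gamma$ has exactly two fillings, $u$ and $u+1$.

A choice of fillings $\gamma\mapsto u_\gamma$ is *continuous* at $\gamma_0$ if $u_\gamma(a)$ is constant for $\gamma$ near $\gamma_0$, for one (equivalently, each) point $a\notin\gamma_0$. In this way the fillings form a double cover of the loop space. A *rule* on a set of loops is a continuous choice of fillings that is invariant under reparametrization, change of base point and reversal.

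A *triple* consists of three paths $p_1,p_2,p_3$ with a common initial point and a common terminal point. Its three loops $p_ip_k^{-1}$ sum to zero mod 2. So if a rule is defined on these loops, the sum of their fillings is a constant in $\mathbb Z_2$. We call this constant the *defect* of the triple. The defect is locally constant wherever it is defined.

**Definition.** For $c>0$, a *$c$-rule* for $g$ is a rule on the loops of length $<2c$ such that every triple of paths of length $<c$ has defect $0$.

**Lemma 2.1.**

*(a) For a $c$-rule, every triple whose three loops have length $<2c$ has defect $0$.*

*(b) If $g$ has a $c'$-rule for every $c'<c$, then it has a $c$-rule.*

*(c) If $g$ has a $c$-rule and $g\le\lambda^2g_{\rm round}$, where $g_{\rm round}$ has curvature $1$, then $c\le\pi\lambda$.*

*Proof.* (a) Let the lengths be $l_1\le l_2\le l_3$. We may assume $l_3\ge c$. Choose $s$ with $l_3-c<s<c-l_2$. Slide the common terminal point back along $p_3$ by arclength $s$, prolonging $p_1$ and $p_2$. The two loops containing $p_3$ keep their lengths. The third grows to length $l_1+l_2+2s<2c$. So the defect is unchanged, and at the end all three paths are shorter than $c$.

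(b) Take $c_n$-rules $u^n$ with $c_n\uparrow c$. Each loop has only two fillings, so we can take their limit along a nonprincipal ultrafilter. Invariance and vanishing of defects pass to the limit.

A loop of length $<2c$ has a path-connected neighbourhood whose members miss a fixed point $a$ and are shorter than $2c_n$ for all large $n$. On this neighbourhood $u^n_\gamma(a)$ is independent of $\gamma$. Hence the limit is continuous.

(c) A triple of constant paths shows that constant loops have filling $0$. If $c>\pi\lambda$, the rule is defined on all circles of latitude of $g_{\rm round}$. By continuity from the constant loop at the north pole, the filling of the equator vanishes at the south pole. Symmetrically, it vanishes at the north pole. This is impossible. ∎

The next lemma produces rules from surfaces.

**Lemma 2.2.** *Let $S$ be a closed surface and let $h,k:S\to M$ be continuous. Suppose that $h$ has odd degree and that $d(h(z),k(z))\ge\delta>0$ for all $z$. Then $g$ has a $\delta$-rule.*

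*Proof.* By Lemma 2.1(b), it suffices to find a $c$-rule for each $c<\delta$. After approximation we may assume that $h$ is smooth and $d(h,k)>c$.

A loop $\gamma$ of length $<2c$ has a connected open neighbourhood $U$ of diameter $<c$. If $h(z)\in U$, then $k(z)\notin U$. For a filling $u$ of $\gamma$ and a regular value $x\in U$ of $h$, put
$$n(u)=\sum_{h(z)=x}u(k(z))\in\mathbb Z_2 .$$
The set $\{z\in h^{-1}(U):u(k(z))=1\}$ is open and closed in $h^{-1}(U)$. So $h$ maps it properly to $U$, and $n(u)$ is the mod 2 degree of this map. Therefore $n(u)$ is independent of $x$, and hence of $U$.

Since $h$ has odd degree, $n(u+1)=n(u)+1$. Let $u_\gamma$ be the filling with $n(u_\gamma)=0$. This choice is invariant. It is continuous because the same $U$ and $x$ serve for all nearby loops.

The three loops of a triple share a point, so one regular value $x$ serves for all three. Adding the three equations $n=0$ shows that an odd multiple of the defect vanishes. ∎

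**Lemma 2.3.** *Under the hypotheses of Theorem 1, $g$ has a $\delta$-rule. The same holds in the setting of Theorem 2 if $d(f(z),f(\tau z))\ge\delta>0$ for all $z$.*

*Proof.* For Theorem 1, take $S=M$, $h=\mathrm{id}$ and $k=F$.

For Theorem 2, realization gives a closed surface $S_0$ and a map $j:S_0\to X$ with $\langle (j^*\alpha)^2,[S_0]\rangle=1$. Let $S\to S_0$ be the pullback of $\hat X$, and denote its involution by $\tau$ as well. Let $h:S\to M$ be induced by $f$, and put $k=h\circ\tau$.

View $M$ as the unit sphere in $\mathbb R^3$. The maps $(h-sk)/|h-sk|$, for $0\le s\le1$, join $h$ to an equivariant map $\varphi:S\to S^2$. The quotient map $S_0\to\mathbb{RP}^2$ pulls the generator of $H^1$ back to $j^*\alpha$. Its mod 2 degree is therefore $\langle (j^*\alpha)^2,[S_0]\rangle=1$. Its lift $\varphi$ has the same mod 2 degree, and so does $h$. Apply Lemma 2.2. ∎

## 3. Nets

For a unit-speed geodesic $\gamma:[0,c]\to M$, let
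$$Q_\gamma(\phi)=\int_0^c\big(\phi'^2-K(\gamma)\,\phi^2\big)\,ds .$$
Call $\gamma$ *stable* if $Q_\gamma(\phi)\ge0$ whenever $\phi(0)=\phi(c)=0$.

**Definition.** A *net $\Gamma$ of size $c$* consists of at most three stable unit-speed geodesics $\gamma_i:[0,c]\to M$ and weights $w_i\ge0$ with $\sum w_i=1$, such that
$$\sum_i w_iQ_{\gamma_i}(\phi)\ge0$$
for at least one of the two functions $\phi=1$ and $\phi=\cos(\pi s/c)$. We write $\int_\Gamma V=\sum w_i\int_{\gamma_i}V$.

By allowing repetitions, we may always list three geodesics. All the conditions are closed. Thus the nets of size $c$ form a compact, possibly empty, set. Moreover, if $g_j\to g$ smoothly and $c_j\to c>0$, then any sequence of nets of size $c_j$ for $g_j$ subconverges to a net of size $c$ for $g$.

**Lemma 3.1.** *Every net of size $c$ satisfies $\int_\Gamma K\le\pi^2/c$. If equality holds, then $K\equiv\pi^2/c^2$ along each $\gamma_i$ with $w_i>0$.*

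*Proof.* If the defining inequality holds for $\phi=1$, then $\int_\Gamma K\le0$. Otherwise, take the weighted sum of the identities
$$Q_{\gamma_i}\Big(\cos\frac{\pi s}c\Big)+Q_{\gamma_i}\Big(\sin\frac{\pi s}c\Big)=\frac{\pi^2}c-\int_{\gamma_i}K$$
and use stability for the sine terms.

In the case of equality, $\sin(\pi s/c)$ is a null vector of the nonnegative form $Q_{\gamma_i}$ whenever $w_i>0$. It therefore solves $\phi''+K\phi=0$. ∎

Nets arise in two ways.

**Lemma 3.2.** *Let $\gamma:\mathbb R/2c\mathbb Z\to M$ be a unit-speed closed geodesic whose arcs of length $c$ are all stable. Then its two halves, each with weight $\frac12$, form a net.*

*Proof.* The sum of the two terms $Q(\cos(\pi s/c))$ is the index form of $\cos(\pi s/c)$ on the whole of $\gamma$. This function vanishes at $s=\pm c/2$, and these points divide $\gamma$ into two stable arcs. So the sum is nonnegative. ∎

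Three distinct points on a circle are affinely independent. This gives the following interpolation fact, which we use twice.

> **(I)** Let $a_i$ be at most three distinct unit vectors in a Euclidean plane, with $\sum w_ia_i=0$ and $\sum w_i=1$. For any real numbers $q_i$ there is a vector $\eta$ such that $q_i-\langle\eta,a_i\rangle=\sum_kw_kq_k$ for every $i$.

Indeed, choose an affine function with values $q_i$ at the points $a_i$. Its value at the origin is $\sum w_kq_k$.

**Lemma 3.3.** *Consider a triple of geodesics from $x$ to $y$, each stable or constant, with maximal length $c>0$. Suppose that no smooth variation of the triple, with $x$ and $y$ allowed to move, makes all three lengths $<c$ for all small positive values of the parameter. Then the geodesics of length $c$ in the triple carry weights for which they form a net and $\sum w_i\gamma_i'(0)=0$.*

*Proof.* Let $\gamma_i$ be the distinct geodesics of length $c$ in the triple, with unit speed. Coincident paths will be varied together. Shorter paths remain shorter than $c$ under small variations. Put $a_i=\gamma_i'(0)$ and $b_i=\gamma_i'(c)$. The vectors $a_i$ are distinct.

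If $x,y$ move with velocities $\xi,\zeta$, the first variation of $L(\gamma_i)$ is $\langle\zeta,b_i\rangle-\langle\xi,a_i\rangle$. These numbers cannot all be negative. By convex separation, there are weights with
$$\sum w_ia_i=0,\qquad\sum w_ib_i=0 .$$
At least two of the weights are positive.

There is a linear isometry $R:T_xM\to T_yM$ with $Ra_i=b_i$ whenever $w_i>0$. If exactly two weights are positive, this holds because the corresponding vectors are opposite at both ends. If three are positive, the weights determine both Gram matrices: for $\{i,j,k\}=\{1,2,3\}$ we have
$$w_k^2=w_i^2+w_j^2+2w_iw_j\langle a_i,a_j\rangle,$$
and likewise for the $b_i$.

Orient $M$, and let $J$ be rotation by $\pi/2$. Put $\phi=1$ if $R$ preserves orientation, and $\phi=\cos(\pi s/c)$ otherwise.

Fix $\xi\in T_xM$. For $w_i>0$, the field
$$X_i=\langle\xi,a_i\rangle\,\gamma_i'+\langle\xi,Ja_i\rangle\,\phi\,J\gamma_i'$$
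has end values $\xi$ and $R\xi$, and its first variation of length is zero. There is at most one index with $w_i=0$. For that index take any field $X_i$ with these end values. Replacing $\xi$ by $-\xi$ if necessary, we may assume its first variation is nonpositive.

Let $q_i$ be the value of $Q_{\gamma_i}$ on the normal component of $X_i$, and choose $\eta$ by (I). Take fields $Y_i$ with $Y_i(0)=\eta$ and $Y_i(c)=0$. The variations
$$\gamma_i^\lambda=\exp_{\gamma_i}\big(\lambda X_i+\tfrac12\lambda^2Y_i\big)$$
have common endpoints. By the second variation formula,
$$\frac{d^2}{d\lambda^2}\Big|_{\lambda=0}L(\gamma_i^\lambda)=q_i-\langle\eta,a_i\rangle=\sum_kw_kq_k\qquad\text{for every }i.$$
If this number were negative, all the lengths would be $<c$ for small $\lambda>0$. Hence
$$\sum_kw_k\,\langle\xi,Ja_k\rangle^2\,Q_{\gamma_k}(\phi)\ge0 .$$
This inequality is unchanged by $\xi\mapsto-\xi$, so it holds for every $\xi$. Summing over an orthonormal basis gives $\sum w_kQ_{\gamma_k}(\phi)\ge0$. ∎

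## 4. Persistence of rules

The next proposition is the main step. It says that, when the metric changes, the decay of the parameter $c$ is controlled by nets alone.

**Proposition 4.1.** *Let $g_t$, $t\ge0$, be a smooth family of metrics with $g_0=g$ and $\partial_tg_t|_{t=0}=-2Vg$. Suppose that $g$ has a $c$-rule, and that $\kappa>0$ satisfies $\int_\Gamma V<\kappa$ for every net $\Gamma$ of size $c$ for $g$. Then $g_t$ has a $(c-\kappa t)$-rule for all sufficiently small $t>0$.*

*Proof.* Let $u$ be the given rule. By compactness, fix $\kappa'<\kappa$ such that $\int_\Gamma V<\kappa'$ for all nets of size $c$.

Write $L$ for $g$-length and $L_t$ for $g_t$-length. Uniformly over paths of bounded length,
$$L_t(p)=L(p)-t\int_pV+O(t^2). \tag{1}$$
Define the open set of loops
$$\mathcal B_\varepsilon=\Big\{\gamma:\ |L(\gamma)-2c|<\varepsilon,\ \ \int_\gamma V>2\kappa'\Big\}.$$
We first extend $u$ over $\mathcal B_\varepsilon$ for small $\varepsilon$. We then check the defects.

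Suppose $\gamma_j\in\mathcal B_{\varepsilon_j}$ with $\varepsilon_j\to0$. Parametrize these loops at constant speed on $\mathbb R/2c\mathbb Z$. A subsequence converges uniformly to a $1$-Lipschitz loop $\gamma_\infty$ with $\int_0^{2c}V(\gamma_\infty(s))\,ds\ge2\kappa'$. By Lemma 3.2 and the choice of $\kappa'$:

> **(∗)** $\gamma_\infty$ is not a unit-speed closed geodesic all of whose arcs of length $c$ are stable.

**Step 1: chords exist.** A *$\sigma$-chord* of a loop $\gamma$ consists of a decomposition $\gamma=ab^{-1}$, up to base point, and a path $e$ with the same endpoints as $a$ and $b$, such that
$$L(ae^{-1})<2c-\sigma,\qquad L(be^{-1})<2c-\sigma .$$
A chord determines a filling of $\gamma$, namely the one that agrees with $u_{ae^{-1}}+u_{be^{-1}}$ away from $e$. If $L(\gamma)<2c$, this filling is $u_\gamma$, by Lemma 2.1(a).

We claim that, for some $\sigma>0$, every loop in $\mathcal B_\sigma$ has a $\sigma$-chord. Otherwise take $\gamma_j\in\mathcal B_{1/j}$ with no $(1/j)$-chord, and pass to a limit $\gamma_\infty$.

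If $d(\gamma_\infty(s),\gamma_\infty(s+c))<c$ for some $s$, then a minimizing geodesic from $\gamma_j(s)$ to $\gamma_j(s+c)$ is a $(1/j)$-chord for large $j$. So all these distances equal $c$. Every arc of $\gamma_\infty$ of parameter length $c$ is then a minimizing unit-speed geodesic. This contradicts (∗).

Fix such a $\sigma$.

**Step 2: the chord does not matter.** We claim that, for some $\varepsilon\in(0,\sigma]$, all $\sigma$-chords of any loop in $\mathcal B_\varepsilon$ determine the same filling.

Otherwise take $\gamma_j\in\mathcal B_{\varepsilon_j}$, with $\varepsilon_j\to0$ and $\gamma_j\to\gamma_\infty$, each having two $\sigma$-chords that disagree. The two chords form four loops, whose fillings sum to the constant $1$. This sum is preserved by any deformation that keeps the four loops shorter than $2c$. We construct such a deformation that makes $\gamma_j$ itself shorter than $2c$. At its end the two chords must agree, which is a contradiction.

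Fix $N$ so large that $m=2c/N$ is less than both $\sigma/16$ and $\operatorname{inj}(g)/4$. For large $j$, the vertices $z^j_k=\gamma_j(km)$, $k\in\mathbb Z/N$, divide $\gamma_j$ into arcs shorter than $2m$.

Slide each chord endpoint back along $\gamma_j$ to the preceding vertex, prolonging the chord. Each of the four loops gains at most $8m<\sigma/2$ in length. Next straighten the $N$ arcs. Now $\gamma_j$ is a geodesic polygon, and the four loops are shorter than $2c-\sigma/2$.

The vertex tuples $z^j$ converge to $z=(\gamma_\infty(km))_k$. Put $P(z)=\sum_kd(z_k,z_{k+1})$, so that $P(z)\le2c$.

There are tuples $z'$ arbitrarily close to $z$ with $P(z')<2c$. If not, then $P(z)=2c$ and $z$ is a local minimum of $P$. The first property makes $\gamma_\infty$ a unit-speed geodesic polygon. The second shows, by inscribing polygons, that $\gamma_\infty$ minimizes length among all uniformly nearby loops. It is then a closed geodesic whose arcs of length $c$ are stable, contrary to (∗).

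Let $\rho=\min\{m,\ \sigma/(4N+4)\}$. Choose such a $z'$, and then a large $j$, with $d(z^j_k,z'_k)<\rho$ for all $k$. Move each vertex $z^j_k$ to $z'_k$ along a minimizing geodesic, prolonging the chords as their endpoints move. The edges remain shorter than $4m$. Each of the four loops gains less than $(2N+2)\rho\le\sigma/2$. This is the required deformation, and the claim follows.

Thus $\sigma$-chords extend $u$ to an invariant choice of fillings $\hat u$ on the open set
$$\mathcal W=\{L<2c\}\cup\mathcal B_\varepsilon .$$
This choice is continuous. Indeed, a $\sigma$-chord of one loop gives continuously varying $\sigma$-chords of all nearby loops, by adding short geodesics at its ends. So $\hat u$ is a rule on $\mathcal W$.

For small $t$, every loop with $L_t(\gamma)<2(c-\kappa t)$ lies in $\mathcal W$. To see this, suppose $L(\gamma)\ge2c$. Then (1) gives $L(\gamma)=2c+O(t)$ and $\int_\gamma V\ge2\kappa-O(t)>2\kappa'$, so $\gamma\in\mathcal B_\varepsilon$.

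It remains to show that, for small $t$, triples with all $g_t$-lengths $<c-\kappa t$ have defect $0$ for $\hat u$. Suppose that this fails at times $t_j\downarrow0$.

**Step 3: a minimal triple of defect 1.** Fix a large $j$ and work in the metric $g_{t_j}$. Take an offending triple, parametrized at constant speed on $[0,1]$. Let $D<c-\kappa t_j$ be its maximal length. Choose $N$ with $D/\sqrt N$ less than the injectivity radius.

Let $\mathcal P$ be the set of triples whose paths are geodesic on each interval $[k/N,(k+1)/N]$ and have energy $\int|\dot p|^2\le D^2$. Each edge has length at most $D/\sqrt N$. So the vertices identify $\mathcal P$ with a compact subset of $M^{3N-1}$. All paths in $\mathcal P$ have length at most $D$, so the defect is defined and locally constant on $\mathcal P$.

Straightening the offending triple gives an element of $\mathcal P$ of defect $1$. Among all such elements, first minimize the largest of the three energies, and then minimize their sum. Call the result $(p^j_1,p^j_2,p^j_3)$, and denote its largest energy by $c_j^2$.

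Consider any piecewise smooth triple that is uniformly close to this one and has energies at most $c_j^2$. Its inscribed polygons form an element of $\mathcal P$ of defect $1$, with no larger energies. This has two consequences.

* Each $p^j_i$ locally minimizes energy with fixed endpoints. It is therefore a stable or constant geodesic, and the maximal length in the triple is $c_j$.
* No smooth variation makes all three lengths $<c_j$. After constant-speed reparametrization, such a variation would lower the largest energy.

A triple with all $g$-lengths $<c$ has defect $0$. So (1) gives
$$c-O(t_j)\le c_j<c-\kappa t_j. \tag{2}$$
In particular $c_j>0$, and Lemma 3.3 applies in the metric $g_{t_j}$.

Pass to a subsequence along which the $p^j_i$ converge smoothly to $g$-geodesics $p_i$ starting at a point $x$, and along which the weights converge. Put
$$I=\{i:L(p_i)=c\}.$$
For $i\in I$, let $a_i$ be the initial unit vector of $p_i$, and let $V_i=\int_{p_i}V$. The limit net has weights $w_i$, $i\in I$, with
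$$\sum w_ia_i=0,\qquad \mu:=\sum w_iV_i<\kappa' .$$

**Step 4: moving the initial point.** For $i\in I$, the vector $a_i$ determines $p_i$, and hence $V_i$. So we may apply (I) after merging repetitions. It gives $\xi\in T_xM$ with
$$V_i-\langle\xi,a_i\rangle=\mu\qquad(i\in I).$$
Let $\Phi$ be the flow of a smooth vector field on $M$ equal to $\xi$ at $x$. Deform the triple by
$$p_i^{j,\theta}(s)=\Phi_{\theta t_j(1-s)}\big(p^j_i(s)\big),\qquad0\le\theta\le1 .$$
The first variation of the length of $p_i$ in this direction is $-\langle\xi,a_i\rangle$. By (1), (2) and smooth convergence, for $i\in I$ we have
$$L(p_i^{j,\theta})\le c+t_j\big((1-\theta)V_i+\theta\mu-\kappa+o(1)\big), \tag{3}$$
uniformly in $\theta$.

For large $j$, each loop $p_i^{j,\theta}(p_k^{j,\theta})^{-1}$ stays in $\mathcal W$ for all $\theta$. There are three cases.

* If $i\notin I$ or $k\notin I$, its limiting length is $<2c$.
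* If $i,k\in I$ and $V_i+V_k\le2\kappa'$, then (3) bounds its length by $2c+t_j(2\kappa'-2\kappa+o(1))<2c$.
* If $i,k\in I$ and $V_i+V_k>2\kappa'$, it lies in $\mathcal B_\varepsilon$.

The defect therefore remains $1$ throughout. But at $\theta=1$ all three paths have $g$-length $<c$, by (3) and the inequality $\mu<\kappa$. Since $u$ is a $c$-rule, the defect is then $0$. This contradiction proves the proposition. ∎

## 5. The sharp area bound

**Theorem 5.1.** *If $g$ has a $c$-rule, then $c^2\le\pi A/4$. Equality implies $K\equiv\pi^2/c^2$.*

*Proof.* Let $g_t$, $0\le t<T=A/8\pi$, be the Ricci flow. Suppose that $c^2>\pi A/4=2\pi^2T$. Choose $\Lambda>\pi^2$ with $c^2>2\Lambda T$, and put
$$c(t)=\sqrt{c^2-2\Lambda t},\qquad E=\{t\in[0,T):g_t\text{ has a }c(t)\text{-rule}\}.$$
Then $0\in E$.

The set $E$ is closed in $[0,T)$. Indeed, let $t_n\in E$ converge to $t<T$, and let $c'<c(t)$. For large $n$, a $c(t_n)$-rule for $g_{t_n}$ restricts to a $c'$-rule for $g_t$. Lemma 2.1(b) then gives $t\in E$.

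Now let $t\in E$. By Lemma 3.1, Proposition 4.1 applies at time $t$ with $V=K_{g_t}$ and $\kappa=\Lambda/c(t)$. By concavity, $c(t+s)\le c(t)-\kappa s$. So $t+s\in E$ for all small $s>0$.

It follows that $E=[0,T)$. The function $c(t)$ is bounded away from zero, while $g_t$ shrinks to a round point. This contradicts Lemma 2.1(c) and proves the inequality.

Suppose now that $c^2=\pi A/4$ but $K\not\equiv\pi^2/c^2$. Choose a smooth function $\psi\ge0$, not identically zero, supported where $K\ne\pi^2/c^2$. By Lemma 3.1, every net of size $c$ with $\int_\Gamma K=\pi^2/c$ has $\int_\Gamma\psi=0$.

So for each $\beta>0$, the quantity $\int_\Gamma K$ stays uniformly below $\pi^2/c$ on the compact set of nets with $\int_\Gamma\psi\ge\beta$. For all small $\varepsilon>0$, every net of size $c$ therefore satisfies
$$\int_\Gamma(K+\varepsilon\psi)\le\pi^2/c+\varepsilon\beta .$$
Fix such an $\varepsilon$. Apply Proposition 4.1 with
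$$V=K+\varepsilon\psi,\qquad g_t=e^{-2tV}g,\qquad\kappa=\pi^2/c+2\varepsilon\beta .$$
The inequality already proved gives $(c-\kappa t)^2\le\frac\pi4\operatorname{Area}(g_t)$ for small $t\ge0$, with equality at $t=0$. Differentiating at $t=0$ and using Gauss–Bonnet, we get
$$2\pi^2+4c\varepsilon\beta=2c\kappa\ \ge\ \frac\pi2\int_MV=2\pi^2+\frac{\pi\varepsilon}2\int_M\psi .$$
Since $\beta>0$ was arbitrary, $\int_M\psi=0$. This is a contradiction. ∎

**Proof of Theorems 1 and 2.** The inequalities follow from Lemma 2.3 and Theorem 5.1. In Theorem 2, take $\delta=\min_z d(f(z),f(\tau z))$; there is nothing to prove if $\delta=0$.

In the equality case of Theorem 1, $M$ is a round sphere of diameter $\delta$, so $F(x)$ must be the antipode of $x$. The converse is clear. ∎

## 6. Applications

**Proof of Theorem 3.** We show that $g$ has a $c$-rule with $c=\ell/4$. Theorem 5.1 then gives $\ell\le2\sqrt{\pi A}$. The use of cycles with two components follows [CC, NR, Sa].

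First observe that there is no $L^1$-continuous family $v_s:M\to\mathbb Z_2$ with $v_0=0$ and $v_1=1$ of the following kind. Each $v_s$ is a sum of fillings of at most two loops, these loops have total length $<4c$, and they vary continuously on each of finitely many closed parameter intervals.

Indeed, the mod 2 boundaries of the sets $\{v_s=1\}$ would form a sweepout. Their mass measures are bounded by the arclength measures of the loops. These arclength measures have no atoms and form a weakly compact family, so there is no concentration of mass. By compactness, the supremal mass is $<4c=\ell$. This contradicts the min-max theorem.

There is no nonconstant closed geodesic of length $<2c$. By Birkhoff's curve shortening, every loop of length $<2c$ therefore contracts to a constant loop through loops of length $<2c$. Define $u_\gamma$ by transporting the filling $0$ backwards along such a contraction.

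Two contractions give the same filling. Otherwise their concatenation would be a family of the excluded kind. The choice $u$ is invariant, because contractions can be reparametrized. It is continuous, because the loop space is locally path-connected.

Suppose that a triple of paths shorter than $c$ has defect $1$. Denote its loops by $\gamma_{12},\gamma_{23},\gamma_{13}$. Run the contractions of $\gamma_{12}$ and $\gamma_{23}$ backwards simultaneously. The sum of their fillings moves from $0$ to
$$u_{\gamma_{12}}+u_{\gamma_{23}}=1+u_{\gamma_{13}} .$$
Then contract $\gamma_{13}$, carrying its filling $1+u_{\gamma_{13}}$ to $1$. The total length is always $<4c$, so this is again an excluded family. Hence $u$ is a $c$-rule. ∎

**Proof of Corollary 4.** (b) The geodesic sphere $\partial B(p,r)$ is a smooth two-sphere. The map $\exp_p(rv)\mapsto\exp_p(-rv)$ moves each point by distance $2r$ in $N$, because $2r\le\operatorname{inj}N$. Intrinsic distances in $\partial B(p,r)$ are no smaller. Apply Theorem 1.

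(a) By taking a limit, we may assume $r<\operatorname{inj}N$. Fix $0<\varepsilon<r/2$.

Embed the closed ball $\bar B(p,r)$ in a sphere $\Sigma$ with polar coordinates $(t,v)\in[0,R]\times S^1$, where $R>r$. Choose these to agree with geodesic polar coordinates for $t\le r$. Extend the metric smoothly to $\Sigma$ so that the complement of the ball has area $<\varepsilon$. To do this, extend it arbitrarily and then shrink it conformally away from the ball.

Choose a continuous function $\chi:[0,R]\to[0,R]$ such that $\chi(0)=R$, $\chi\ge r-\varepsilon$ on $[0,\varepsilon]$, and $\chi(t)=\max(r-t,0)$ for $t\ge\varepsilon$. Then $F(t,v)=(\chi(t),-v)$ is a continuous self-map of $\Sigma$. We estimate the displacement of $x=(t,v)$.

* If $t\le\varepsilon$, the triangle inequality through $p$ gives $d(x,F(x))\ge r-2\varepsilon$.
* If $t\ge r$, then $F(x)=p$ and $d(x,F(x))\ge r$.
* If $\varepsilon\le t\le r$, then $x$ and $F(x)$ are joined by a geodesic of length $r$ that is minimizing in $N$. So every path between them inside the ball has length at least $r$. A path that meets the boundary has length at least $(r-t)+t=r$.

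Theorem 1 gives $\operatorname{Area}B(p,r)+\varepsilon\ge\frac4\pi(r-2\varepsilon)^2$. Let $\varepsilon\to0$.

Equality holds in (a) for the unit $S^2$ with $r=\pi$, and in (b) for the unit $S^3$ with $r=\pi/2$. ∎
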